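\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\head}[1]{\par\bigskip\bigskip\centerline{\bf #1}\nopagebreak\bigskip}
\newcommand{\subhead}[1]{\par\bigskip{\bf #1}\par\nopagebreak}
\newcommand{\stm}[1]{\par\medskip{\bf #1}\ }
\newcommand{\pf}{\par\medskip P r o o f.\quad}
\newcommand{\eop}{\hfill\rule{0.5em}{0.5em}\par\medskip}

\begin{document}

\title{On the transport exponents of Jacobi matrices\\ with Cantor spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The spreading of a wave packet is studied for Jacobi matrices with a doubling
spectral measure, a uniformly perfect spectrum and polynomially bounded
solutions. The part of the packet with energy $\lambda$ is shown to reach, at
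time $t$, the distance $1/\omega([\lambda-1/t,\lambda+1/t])$, up to a factor
$t^{o(1)}$, where $\omega$ is the equilibrium measure of the spectrum. This
determines the growth exponents of all positive moments, without averaging in
time. The formula conjectured by Pi\'echon for the Fibonacci Hamiltonian is
obtained for every coupling, and the formula conjectured by Mantica is obtained
for every real polynomial Julia set.
\end{abstract}

\head{Introduction}

{\bf 1.} \ Let $J$ be a bounded Jacobi matrix,
\[
(Ju)_k=b_{k-1}u_{k-1}+a_ku_k+b_ku_{k+1},\qquad a_k\in\R,\quad b_k>0, \tag{0.1}
\]
either doubly-infinite ($k\in\Z$) or semi-infinite ($k\ge0$, $u_{-1}=0$), and
let $e_k$ be the standard basis. The spreading of the wave packet
$\psi(t)=e^{-itJ}e_0$ is measured by the moments and the transport exponents
\[
M_p(t)=\sum_k(1+|k|)^p|\psi_k(t)|^2,\qquad
\beta^\pm(p)=\mathop{{\lim}^\pm}_{t\to\infty}\frac{\log M_p(t)}{p\log t},
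\qquad p>0, \tag{0.2}
\]
where $\lim^+=\limsup$ and $\lim^-=\liminf$. Periodic matrices have
$\beta^\pm=1$. For singular continuous spectrum the exponents can lie strictly
between $0$ and $1$, and it is a long-standing problem to find them even in the
standard models. These are the Jacobi matrices of self-similar measures, the
Jacobi matrices of the equilibrium measures of real polynomial Julia sets
(Julia matrices), and the Sturmian matrices
\[
b_k=1,\qquad a_k=V\chi_{[1-\alpha,1)}(k\alpha+\theta\ {\rm mod}\ 1),
\qquad k\in\Z, \tag{0.3}
\]
with coupling $V>0$, irrational frequency $\alpha\in(0,1)$ and phase $\theta$.
For $\alpha=(\sqrt5-1)/2$ the matrix (0.3) is the Fibonacci Hamiltonian.

The generalized dimensions of a probability measure $\nu$ are
\[
D^\pm_q(\nu)=\mathop{{\lim}^\pm}_{r\to0}
\frac{\log\int\nu([\lambda-r,\lambda+r])^{q-1}d\nu(\lambda)}{(q-1)\log r},
\qquad q\ne1. \tag{0.4}
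\]
Guarneri [2] and Last [3] bounded the time-averaged exponents from below by the
Hausdorff dimension of the spectral measure $\rho$ of $e_0$. Barbaroux,
Germinet and Tcheremchantsev [4] improved the bound to
$D^\pm_{1/(1+p)}(\rho)$. The computations of Guarneri and Mantica [5]
indicated, however, that the exponents depend on $p$ even when all dimensions
of $\rho$ coincide. On the basis of renormalization arguments and numerical
evidence, the exact relation
\[
\beta(p)=D_{1-p} \tag{0.5}
\]
was proposed by Pi\'echon [6] for the Fibonacci chain and by Mantica [7] for
Julia matrices. The dimensions here are those of the density of states. In the
Fibonacci case the moments are averaged over the initial site or, equivalently,
over the phase.

The rigorous results on (0.5) known to us are one-sided or concern
$p=\infty$. Guarneri and Schulz-Baldes [8] and Barbaroux and Schulz-Baldes [9]
obtained upper bounds for self-similar spectra; for Julia matrices the bound of
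[9] is in terms of the generalized dimensions. Bellissard, Guarneri and
Schulz-Baldes [10] proved lower bounds of this type for low phase-averaged
moments of certain quasi-periodic operators. For Sturmian matrices, upper and
lower bounds that do not match at finite $p$ were found by Damanik, Killip and
Lenz [11], Killip, Kiselev and Last [12], and Damanik and Tcheremchantsev [13],
among others. Damanik, Gorodetski and Yessen [14] computed the limit as
$p\to\infty$ of the time-averaged Fibonacci exponents for every coupling.

\medskip

{\it Let $\omega$ be the equilibrium measure of the spectrum. Under conditions
A)--C) below we prove that for every $p>0$
\[
M_p(t)=t^{o(1)}\int
\frac{d\rho(\lambda)}{\omega([\lambda-1/t,\lambda+1/t])^p},
\qquad t\to\infty. \tag{0.6}
\]
No averaging in time is involved. The conditions hold for the Jacobi matrix of
any doubling measure on a uniformly perfect compact set. They also hold for the
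matrices (0.3), with any $V$ and $\theta$, if $\alpha$ has bounded partial
quotients. As a consequence, (0.5) is true for all Julia matrices and, after
averaging over the phase, for all these Sturmian matrices. The Fibonacci
Hamiltonian is included at every coupling.}

\bigskip

{\bf 2. \ Notation.} \ We write $\Sigma$ for the spectrum of $J$, $E(\cdot)$
for its spectral projections, and $\rho=(E(\cdot)e_0,e_0)$. Put
$B(\lambda,r)=[\lambda-r,\lambda+r]$ and
\[
\ell(\lambda,t)=\frac1{\omega(B(\lambda,1/t))},\qquad
G(z)=\int\log|z-s|\,d\omega(s)-\log\capa\Sigma. \tag{0.7}
\]
Thus $G$ is the Green function of the complement of $\Sigma$ with pole at
infinity. The projection onto the sites $|k|\ge N$ is denoted by $\Pi_N$.

The solutions of the difference equation $Ju=\lambda u$ with $P_0=Q_{-1}=1$,
$P_{-1}=Q_0=0$ are denoted by $P_k(\lambda)$, $Q_k(\lambda)$. They are
polynomials of degree at most $|k|$, and
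\[
e_k=P_k(J)e_0+Q_k(J)e_{-1}. \tag{0.8}
\]
In the semi-infinite case we agree that $Q_k=0$ and $e_{-1}=0$.

The letters $c,C$ stand for positive constants that may change from line to
line. They depend only on the constants in the hypotheses, on an upper bound
for $\|J\|$ and on the parameters fixed in the statement at hand. We write
$f\asymp g$ if $cf\le g\le Cf$.

\bigskip

{\bf 3.} \ The free matrix $a_k=0$, $b_k=1$ suggests the form of the answer.
Its Jost solution at the energy $z$ has modulus $e^{-kG(z)}$. The evolution up
to time $t$ is governed by the energies $z=\lambda+i/t$, so the packet reaches
the distance $1/G(\lambda+i/t)$, which is comparable with $\ell(\lambda,t)$.

Our matrices have no Jost solutions. In the inverse problem for non-stabilized
Jacobi matrices, Kudryavtsev [1] got around the same obstacle in three moves.
He took the Weyl solutions, multiplied them by a factor obtained by splitting
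the boundary argument of an analytic function into parts, and applied the
Cauchy formula. Our upper bound in the dynamical problem has a similar outline. The
function to be factorized is now the one with modulus $e^{NG}$. The part of its
argument that is a multiple of $\pi$ gives a polynomial, and the bounded
remainder gives a factor of at most power growth. Multiplication by the
polynomial shows that the Weyl solutions decay essentially as fast as Jost
solutions would.

\bigskip

{\bf 4.} \ The proof consists of the following steps.

1) Section 1 compares $G(\lambda+i/t)$ with $1/\ell(\lambda,t)$.

2) Section 2 contains the factorization (Theorem 1) and the resulting estimate
of the Weyl solutions.

3) In Section 3 the Cauchy--Green formula turns this estimate into an upper
bound for $\|\Pi_N\psi(t)\|$. The lower bound needs a different idea. If $N$ is
much smaller than $\ell(\lambda,t)$, then on $B(\lambda,1/t)$ any vector
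supported in $|k|<N$ is described, up to a negligible error, by two polynomials
of bounded degree. We eliminate one of them by complex conjugation, and the
other cannot imitate $e^{-its}$. The two bounds form Theorem 2.

4) Section 4 verifies the conditions for the models above, and Section 5
computes their exponents (Theorem 5 and its corollaries).

\bigskip

{\bf 5.} \ The conditions on $J$ are the following.

\medskip

A) {\it The set $\Sigma$ is uniformly perfect: there is $c_0\in(0,1)$ such that
for all $\lambda\in\Sigma$ and $0<r\le1$ some $\lambda'\in\Sigma$ satisfies
$c_0r\le|\lambda-\lambda'|\le r$.}

B) {\it The measure $\rho$ is doubling on $\Sigma$:
$\rho(B(\lambda,2r))\le C\rho(B(\lambda,r))$ for all $\lambda\in\Sigma$ and
$r>0$.}

C) {\it For some $\gamma\ge0$ we have
$|P_k(\lambda)|+|Q_k(\lambda)|\le C(1+|k|)^\gamma$ for all $\lambda\in\Sigma$
and all $k$.}

\medskip

For a semi-infinite matrix, C) follows from A) and B) (Theorem 3). For a
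doubly-infinite matrix with $b_k=1$, all three follow from one condition on the
solutions (Theorem 4):

\medskip

D) {\it There is $K\ge1$ such that, for every $\lambda\in\Sigma$ and every real
solution of $Ju=\lambda u$, the masses
$w(\Lambda)=\sum_{k\in\Lambda}(u_k^2+u_{k+1}^2)$ of any two adjacent intervals
$\Lambda,\Lambda'\subset\Z$ of equal length satisfy
$w(\Lambda')\le Kw(\Lambda)$.}

\stm{Remark.} Several tools are borrowed. Building a
polynomial by discretizing the equilibrium measure is classical; see [15] for
uniformly perfect sets. Upper bounds on transport were derived from the growth
of polynomials or of solutions at complex energies in [8], [9], [13]. The proof
of Lemma 4.1 uses a variant of the Jitomirskaya--Last inequality [16], with the
Hilbert--Schmidt length scale of [12]. Lemmas 1.1 and 1.2 are standard and are
proved for completeness. Basic facts of potential theory are taken from [17].

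\head{1. The Green function of the spectrum and auxiliary results}

Condition A) is assumed throughout Sections 1--3.

\stm{Lemma 1.1.} {\it Let $\nu$ be a doubling probability measure on $\Sigma$.
There are $\kappa,\sigma>0$ such that for $\lambda\in\Sigma$ and
$0<r\le R\le1$}
\[
cr^\sigma\le\nu(B(\lambda,r))\le C(r/R)^\kappa\,\nu(B(\lambda,R)). \tag{1.1}
\]

\pf The left inequality is obtained by doubling $r$ until the interval contains
$\Sigma$. For the right one take $\lambda'$ from A). The interval
$B(\lambda',c_0r/2)$ lies in $B(\lambda,2r)\setminus B(\lambda,c_0r/4)$. Its
measure is at least $c\nu(B(\lambda',3r))\ge c\nu(B(\lambda,2r))$. Hence
$\nu(B(\lambda,c_0r/4))\le(1-c)\nu(B(\lambda,2r))$ for all $r\le1$, and it
remains to iterate. \eop

By (0.7), for real $s$ the function $G(s+iy)$ is even in $y$ and increases with
$|y|$. It is positive and harmonic for $y>0$. The Herglotz representation and
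the Harnack inequality therefore give, for real $s,\lambda$,
\[
G(s+iY)\le\frac Yy\,G(s+iy),\qquad 0<y\le Y, \tag{1.2}
\]
\[
G(s+iy)\asymp G(\lambda+iy),\qquad |s-\lambda|\le y. \tag{1.3}
\]
From (1.3) and the monotonicity in $|y|$,
\[
G(z)\le CG(\lambda+iy),\qquad |z-\lambda|\le y. \tag{1.4}
\]

\stm{Lemma 1.2.} {\it The measure $\omega$ is doubling on $\Sigma$. There is
$\kappa>0$ such that for $\lambda\in\Sigma$ and $0<y\le1$}
\[
G(\lambda+iy)\asymp\omega(B(\lambda,y)),\qquad
cy\le G(\lambda+iy)\le Cy^\kappa. \tag{1.5}
\]

\pf By Pommerenke's theorem [18], A) implies
$\capa(\Sigma\cap B(\lambda,r))\ge cr$ for $\lambda\in\Sigma$, $r\le1$. By the
Wiener criterion, $G$ is then continuous and vanishes on $\Sigma$. So for every
$y>0$
\[
G(\lambda+iy)=G(\lambda+iy)-G(\lambda)
=\frac12\int\log\Bigl(1+\frac{y^2}{(s-\lambda)^2}\Bigr)d\omega(s)
\ge c\,\omega(B(\lambda,y)).
\]
The same formula shows that $G(\lambda+i)\ge c$, and (1.2) gives
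$G(\lambda+iy)\ge cy$ for $y\le1$.

Let $y\le1$. In the disk $\mathcal D=\{|z-\lambda|<y\}$ write the Riesz
decomposition
\[
G(z)=h(z)-\int_{\mathcal D}g(z,s)\,d\omega(s).
\]
Here $h\ge G\ge0$ is harmonic, and the Green function of the disk satisfies
$g(z,s)\le\log(2y/|z-s|)$. Integrate this identity against the equilibrium
measure of $\Sigma'=\Sigma\cap B(\lambda,y/2)$. The left side gives zero. By the
Harnack inequality, $h$ gives at least $c\,h(\lambda+iy/2)$. By Frostman's
theorem, $g(\cdot,s)$ gives at most $\log(2y/\capa\Sigma')\le C$. Thus
\[
G(\lambda+iy)\le2G(\lambda+iy/2)\le2h(\lambda+iy/2)\le C\omega(B(\lambda,y)).
\]
This proves the first relation in (1.5). Next,
\[
\omega(B(\lambda,2y))\le CG(\lambda+2iy)\le2CG(\lambda+iy)
\le C'\omega(B(\lambda,y)),\qquad y\le1,
\]
while $\omega(B(\lambda,y))\ge c$ for $y\ge1$. So $\omega$ is doubling, and
Lemma 1.1 yields the last inequality in (1.5). \eop

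\stm{Lemma 1.3.} {\it Assume B) and fix an integer $m\ge0$. Let
$\lambda\in\Sigma$, $t\ge1$ and $B=B(\lambda,1/t)$. For all complex polynomials
$q_1,q_2,q_3$ of degree at most $m$,}
\[
\int_B|q_1(s)e^{-its}+q_2(s)e^{its}+q_3(s)|^2d\rho(s)
\ge c\,\rho(B)\max_B|q_1|^2. \tag{1.6}
\]

\pf The substitution $x=t(s-\lambda)$ takes $\rho|_B/\rho(B)$ to a probability
measure $\nu$ on $[-1,1]$. If $\lambda'\in\Sigma\cap B$ and $r\le1$, then by
(1.1) and B)
\[
\rho(B(\lambda',r/t))\le Cr^\kappa\rho(B(\lambda,2/t))\le C'r^\kappa\rho(B).
\]
So $\nu$ gives mass at most $C'r^\kappa$ to each open interval of length
$r\le1$. The probability measures on $[-1,1]$ with this property have no atoms
and form a weakly compact set.

The triples of polynomials of degree at most $m$ with
$\sum_j\max_{[-1,1]}|q_j|=1$ also form a compact set. For each such triple,
$f=q_1e^{-ix}+q_2e^{ix}+q_3$ is a nonzero entire function, so it has finitely
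many zeros in $[-1,1]$. Hence $\int|f|^2d\nu$ is a positive continuous function
on the product of the two compact sets. Its minimum is positive, and (1.6)
follows by homogeneity. \eop

\head{2. Factorization and decay of the Weyl solutions}

In the upper half-plane put
$\Theta(z)=\int\log(z-s)\,d\omega(s)-\log\capa\Sigma$, so that $\re\Theta=G$.
Let $I$ be the convex hull of $\Sigma$.

\stm{Theorem 1 (factorization).} {\it For every integer $N\ge1$,
\[
e^{N\Theta(z)}=T_N(z)R_N(z),\qquad
R_N(z)=\exp\Bigl\{\frac1\pi\int_I\frac{\xi_N(s)}{s-z}\,ds\Bigr\}, \tag{2.1}
\]
where $T_N$ is a real polynomial of degree $N$ with real zeros, and $\xi_N$ is
real with $|\xi_N|\le\pi/2$. With $\kappa$ from Lemma 1.2,}
\[
\max_\Sigma|T_N|\le CN^{1/\kappa},\qquad
|T_N(z)|\ge c\,|\im z|\,e^{NG(z)}\quad\text{for } 0<|\im z|\le1. \tag{2.2}
\]

\pf The distribution function $\Omega(s)=\omega((-\infty,s])$ is continuous.
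Let $\nu_N(s)$ be the integer part of $N\Omega(s)+\frac12$. It grows from $0$
to $N$ by unit jumps at points $s_1,\dots,s_N\in I$. Put
\[
T_N(z)=(\capa\Sigma)^{-N}\prod_{j=1}^N(z-s_j),\qquad
\xi_N=\pi(\nu_N-N\Omega).
\]
Then $|\xi_N|\le\pi/2$, and $\xi_N=0$ outside $I$. Integration by parts gives
\[
N\Theta(z)-\log T_N(z)=\int\log(z-s)\,d(N\Omega-\nu_N)(s)
=\frac1\pi\int_I\frac{\xi_N(s)}{s-z}\,ds,
\]
which is (2.1). For $0<y=\im z\le1$,
\[
\bigl|\log|R_N(z)|\bigr|\le\frac12\int_I\frac{ds}{|s-z|}
\le\log\Bigl(1+\frac{|I|}y\Bigr).
\]
Therefore $cy\,e^{NG(z)}\le|T_N(z)|\le Cy^{-1}e^{NG(z)}$. By symmetry the lower
bound holds in both half-planes. Finally, let $\lambda\in\Sigma$ and
$y=N^{-1/\kappa}$. The zeros of $T_N$ are real, so
$|T_N(\lambda)|\le|T_N(\lambda+iy)|$. Since $NG(\lambda+iy)\le C$ by (1.5),
this is at most $CN^{1/\kappa}$. \eop

Put $\varphi(z)=(J-z)^{-1}e_0$. On each side of the origin this vector is a
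multiple of the Weyl solution, that is, of the solution which is
square-summable on that side.

\stm{Lemma 2.1.} {\it For $N\ge1$ and $0<|\im z|\le1$,}
\[
\|\Pi_N\varphi(z)\|\le CN^{1/\kappa}|\im z|^{-2}e^{-NG(z)}. \tag{2.3}
\]

\pf The function $(T_N(z)-T_N(s))/(s-z)$ is a polynomial in $s$ of degree
$N-1$, and $\Pi_NJ^je_0=0$ for $j<N$. Hence
$T_N(z)\Pi_N\varphi(z)=\Pi_NT_N(J)\varphi(z)$. It remains to use (2.2) and the
bound $\|\varphi(z)\|\le|\im z|^{-1}$. \eop

\head{3. Deduction of the two-sided estimate for the wave packet}

In this section $\eta\in(0,1)$ is fixed and $N\ge1$ is an integer. We consider
the sets of energies
\[
F^+=\{\lambda\in\Sigma:\ \ell(\lambda,t)\ge t^{-\eta}N\},\qquad
F^-=\{\lambda\in\Sigma:\ \ell(\lambda,t)\ge t^{\eta}N\}.
\]

\subhead{Estimate from above}

\stm{Lemma 3.1.} {\it Fix $n>0$. For all $t\ge1$ and $N\ge1$,}
\[
\|\Pi_N\psi(t)\|\le\rho(F^+)^{1/2}+C(tN)^{-n}. \tag{3.1}
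\]

\pf If $N\ge t^2$, Taylor's formula for $e^{-its}$ gives
\[
\|\Pi_N\psi(t)\|\le\frac{(t\|J\|)^N}{N!}\le(e\|J\|N^{-1/2})^N\le C(tN)^{-n}.
\]

Let $N<t^2$. By mollifying an indicator function we find a smooth $\chi$,
$0\le\chi\le1$, with $|\chi^{(j)}|\le C_jt^j$, which equals $1$ on
$\Sigma\setminus F^+$ and is supported in the open $1/t$-neighborhood of this
set. Put $f(s)=\chi(s)e^{-its}$. Then $|f^{(j)}|\le C_j't^j$ and
\[
\|\psi(t)-f(J)e_0\|^2\le\rho(F^+). \tag{3.2}
\]
Fix a smooth function $\vartheta$ supported in $[-1,1]$ and equal to $1$ on
$[-\frac12,\frac12]$. For an integer $m\ge2$ put
\[
\tilde f(s+iy)=\vartheta(ty)\sum_{j=0}^m f^{(j)}(s)\frac{(iy)^j}{j!}.
\]
Direct differentiation gives $|\bar\partial\tilde f(s+iy)|\le Ct|ty|^m$. By the
Cauchy--Green formula and the spectral theorem (this is the
Helffer--Sj\"ostrand formula, see [19]),
\[
f(J)e_0=\frac1\pi\iint\bar\partial\tilde f(s+iy)\,\varphi(s+iy)\,ds\,dy.
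\tag{3.3}
\]
On the support of $\tilde f$ we have $|y|\le1/t$ and $|s-\lambda|\le1/t$ for
some $\lambda\in\Sigma\setminus F^+$. There, by (1.2), (1.3) and (1.5),
\[
NG(s+iy)\ge N|ty|\,G(s+i/t)\ge\frac{cN|ty|}{\ell(\lambda,t)}\ge ct^\eta|ty|.
\]
We insert (2.3) in (3.3) and substitute $x=t|y|$. The variable $s$ ranges over a
bounded interval, so
\[
\|\Pi_Nf(J)e_0\|\le CN^{1/\kappa}t^2\int_0^1x^{m-2}e^{-ct^\eta x}dx
\le Ct^{2/\kappa+2-\eta(m-1)}.
\]
For large $m$ this is at most $Ct^{-3n}\le C(tN)^{-n}$. Together with (3.2),
this proves (3.1). \eop

\subhead{Estimate from below}

\stm{Lemma 3.2.} {\it Assume B) and C). There are $c>0$ and $t_0$ such that for
all $t\ge t_0$ and $N\ge1$}
\[
\|\Pi_N\psi(t)\|^2\ge c\,\rho(F^-). \tag{3.4}
\]

\pf We may assume that $F^-$ is not empty. Then $N\le Ct$ by (1.5).

\smallskip

1. By (0.8),
\[
\psi(t)-\Pi_N\psi(t)=U_0(J)e_0+U_1(J)e_{-1},
\]
where $U_0=\sum_{|k|<N}\psi_k(t)P_k$ and $U_1=\sum_{|k|<N}\psi_k(t)Q_k$. These
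are polynomials of degree less than $N$. By C) they are bounded on $\Sigma$ by
$CN^{\gamma+1}\le C't^{\gamma+1}$. The Bernstein--Walsh inequality gives
\[
|U_j(z)|\le Ct^{\gamma+1}e^{NG(z)},\qquad z\in\mathbf C,\quad j=0,1. \tag{3.5}
\]

2. Fix $\lambda\in F^-$ and put $B=B(\lambda,1/t)$. In the disk
$|z-\lambda|\le t^{\eta-1}$ we have, by (1.4), (1.2) and (1.5),
\[
G(z)\le CG(\lambda+it^{\eta-1})\le Ct^\eta G(\lambda+i/t)
\le\frac{C't^\eta}{\ell(\lambda,t)}\le\frac{C'}N.
\]
So $|U_j|\le Ct^{\gamma+1}$ in this disk. Let $\sigma$ be the exponent in (1.1)
for $\rho$, and fix an integer $m$ with $\eta m\ge\gamma+2+\sigma/2$. Let
$\tilde U_j$ be the Taylor polynomial of $U_j$ of degree $m$ at $\lambda$. If
$t^\eta\ge2$, the Cauchy estimates give
\[
\max_B|U_j-\tilde U_j|\le Ct^{\gamma+1-\eta m}\le C't^{-1}\rho(B)^{1/2}.
\]
Put $f(s)=e^{-its}-\tilde U_0(s)$ and
\[
x=E(B)\bigl(f(J)e_0-\tilde U_1(J)e_{-1}\bigr).
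\]
With $U_j$ in place of $\tilde U_j$ this vector would be $E(B)\Pi_N\psi(t)$.
Therefore
\[
\|x\|\le\|E(B)\Pi_N\psi(t)\|+Ct^{-1}\rho(B)^{1/2}. \tag{3.6}
\]

3. We now eliminate $e_{-1}$. For a function $g$ on $\R$ write
$g^*(s)=\overline{g(s)}$. The matrix $J$ is real, so the coordinatewise
conjugate of $x$ is
\[
\bar x=E(B)\bigl(f^*(J)e_0-\tilde U_1^*(J)e_{-1}\bigr).
\]
Let $q=\tilde U_1/\max_B|\tilde U_1|$ if $\tilde U_1\ne0$, and $q=1$ otherwise.
In both cases $\max_B|q|=1$ and $q^*\tilde U_1=q\,\tilde U_1^*$. Hence
\[
q^*(J)x-q(J)\bar x=E(B)\,(q^*f-qf^*)(J)\,e_0.
\]
Both $x$ and $\bar x$ lie in the range of $E(B)$, so the left side has norm at
most $2\|x\|$. On the right,
\[
q^*f-qf^*=q^*e^{-its}-q\,e^{its}+(q\,\tilde U_0^*-q^*\tilde U_0).
\]
Lemma 1.3, applied with degree $2m$, gives $2\|x\|\ge c\rho(B)^{1/2}$. For large
$t$ the last term of (3.6) can be absorbed, and we obtain
\[
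\|E(B)\Pi_N\psi(t)\|^2\ge c\,\rho(B). \tag{3.7}
\]

4. Choose a maximal subset of $F^-$ whose points are more than $1/t$ apart. The
corresponding intervals $B$ cover $F^-$, and no point lies in more than three of
them. Summing (3.7) over these intervals gives (3.4). \eop

Lemmas 3.1 and 3.2 lead to the following result.

\stm{Theorem 2.} {\it Let $J$ satisfy A)--C), and fix $\eta\in(0,1)$, $n>0$ and
$p>0$. There is $t_0$ such that for $t\ge t_0$ and $N\ge1$
\[
c\,\rho\{\ell(\cdot,t)\ge t^\eta N\}\le\sum_{|k|\ge N}|\psi_k(t)|^2
\le2\rho\{\ell(\cdot,t)\ge t^{-\eta}N\}+C(tN)^{-n}, \tag{3.8}
\]
and
\[
c\,t^{-\eta p}S_p(t)\le M_p(t)\le C\,t^{\eta p}S_p(t),\qquad
S_p(t)=\int\ell(\lambda,t)^pd\rho(\lambda). \tag{3.9}
\]
The numbers $c,C,t_0$ depend only on $\eta,n,p$, the constants in A)--C) and an
upper bound for $\|J\|$.}

\pf Only (3.9) remains to be proved. Summation by parts gives
\[
M_p(t)\asymp1+\sum_{N\ge1}N^{p-1}\|\Pi_N\psi(t)\|^2.
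\]
In the same way, for every measurable $X\ge0$,
\[
1+\sum_{N\ge1}N^{p-1}\rho\{X\ge N\}\asymp1+\int X^pd\rho.
\]
We take $X=t^{\mp\eta}\ell(\cdot,t)$, use (3.8) with $n=p+1$, and note that
$S_p(t)\ge1$. \eop

\head{4. Verification of the conditions}

\subhead{Semi-infinite matrices}

\stm{Theorem 3.} {\it For a semi-infinite Jacobi matrix, A) and B) imply C).}

\pf The polynomials $P_k$ are orthonormal in $L^2(\rho)$. Let $k\ge1$, and let
the maximum $M$ of $|P_k|$ on $\Sigma$ be attained at $\lambda$. Put
$r=k^{-1/\kappa}$. By (1.4) and (1.5), $G\le C/k$ in the disk
$|z-\lambda|\le r$, so $|P_k|\le CM$ there by the Bernstein--Walsh inequality.
The Cauchy estimate for $P_k'$ then shows that $|P_k|\ge M/2$ on
$B(\lambda,cr)$. By (1.1), $1\ge cM^2r^\sigma$, that is,
$M\le Ck^{\sigma/(2\kappa)}$. \eop

\subhead{Doubly-infinite matrices}

\medskip

Let $b_k=1$ and let D) hold. Fix $\lambda\in\Sigma$. For $y>0$ let $\varphi^R$
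and $\varphi^L$ be the Weyl solutions at $z=\lambda+iy$, normalized by
\[
\sum_{k\ge0}|\varphi^R_k|^2=\sum_{k\le-1}|\varphi^L_k|^2=1.
\]
Green's identity gives
\[
\im\bigl(\overline{\varphi^R_0}\,\varphi^R_{-1}\bigr)=y,\qquad
\im\bigl(\overline{\varphi^L_0}\,\varphi^L_{-1}\bigr)=-y. \tag{4.1}
\]
On the two-dimensional space of real solutions of $Ju=\lambda u$ we define the
quadratic forms
\[
H_y^R(u)=y^{-2}|u_0\varphi^R_{-1}-u_{-1}\varphi^R_0|^2,\qquad
H_y^L(u)=y^{-2}|u_0\varphi^L_{-1}-u_{-1}\varphi^L_0|^2.
\]

\stm{Lemma 4.1.} {\it There is $\delta\in(0,1]$, depending only on $K$, such
that both $H=H^R$ and $H=H^L$ satisfy}
\[
c(Y/y)^\delta H_Y\le H_y\le C(Y/y)^{2-\delta}H_Y,\qquad 0<y\le Y\le1.
\tag{4.2}
\]

\pf The reflection $k\mapsto-1-k$ preserves D) and exchanges the two forms, so
we treat $H=H^R$.

\smallskip

1. For $l\ge1$ put $\Gamma_l(u)=\sum_{k=0}^lu_k^2$. Then
$\Gamma_l\le w([0,l-1])\le2\Gamma_l$. By D), doubling $l$ multiplies
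$w([0,l-1])$ by a number between $1+1/K$ and $1+K$. Hence
\[
c(l'/l)^{\gamma_1}\Gamma_l\le\Gamma_{l'}\le C(l'/l)^{\gamma_2}\Gamma_l,
\qquad 1\le l\le l', \tag{4.3}
\]
where $\gamma_1=\log_2(1+1/K)$ and $\gamma_2=\log_2(1+K)$. Let $\Delta_l^2$ be
the determinant of $\Gamma_l$ in the basis $P(\lambda),Q(\lambda)$. By the
Cauchy--Binet formula,
\[
\Delta_l^2=\sum_{0\le j<k\le l}(P_jQ_k-P_kQ_j)^2.
\]
We have $\Delta_1=1$, and (4.3) remains true with $\Delta$ in place of
$\Gamma$. For $y\le1$ let $l(y)$ be the least $l\ge1$ with $y\Delta_l\ge1$. Then
$y\Delta_{l(y)}\asymp1$.

\smallskip

2. Let $v$ be the complex solution of $Jv=\lambda v$ that agrees with
$\varphi^R$ at $k=-1,0$. By variation of constants,
\[
\varphi^R_k-v_k=iy\sum_{0\le j<k}(P_kQ_j-P_jQ_k)\varphi^R_j,\qquad k\ge0.
\]
The norm of the right side on $[0,l]$ is at most $y\Delta_l$. Therefore
\[
\Gamma_l(\re v)+\Gamma_l(\im v)\le(1+y\Delta_l)^2.
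\]
By (4.1), the Wronskian of $\re v$ and $\im v$ has modulus $y$. It follows that
$\re v,\im v$ is an orthonormal basis for $H_y$, and that $H_y$ has determinant
$y^{-2}$ in the basis $P,Q$. In the basis $\re v,\im v$ the form $\Gamma_l$ thus
has trace at most $(1+y\Delta_l)^2$ and determinant $(y\Delta_l)^2$. For
$l=l(y)$ both of its eigenvalues are comparable with $1$, so
\[
H_y\asymp\Gamma_{l(y)}. \tag{4.4}
\]

3. Let $y\le Y\le1$. Then $l(y)\ge l(Y)$ and
\[
Y/y\asymp\Delta_{l(y)}/\Delta_{l(Y)}\le C\bigl(l(y)/l(Y)\bigr)^{\gamma_2}.
\]
Now (4.3) and (4.4) give the left inequality in (4.2), with
$\delta=\gamma_1/\gamma_2$. The product of the two eigenvalues of $H_y$ relative
to $H_Y$ is $(Y/y)^2$. Since each is at least $c(Y/y)^\delta$, each is at most
$C(Y/y)^{2-\delta}$. \eop

\stm{Theorem 4.} {\it For a doubly-infinite Jacobi matrix with $b_k=1$,
condition D) implies A), B) and C). The constants depend only on $K$ and an upper
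bound for $\|J\|$.}

\pf Condition C) follows from (4.3) and its reflected version, applied to $P$
and $Q$.

Put $n^R=\varphi^R_{-1}/\varphi^R_0$ and $n^L=\varphi^L_{-1}/\varphi^L_0$. By
(4.1), the numbers $\tau_R=\im n^R$ and $\tau_L=-\im n^L$ are positive, and
\[
H^R_y(u)=\frac{|u_0n^R-u_{-1}|^2}{y\tau_R},\qquad
H^L_y(u)=\frac{|u_0n^L-u_{-1}|^2}{y\tau_L}.
\]
The diagonal element of the resolvent is
$((J-z)^{-1}e_0,e_0)=1/(n^L-n^R)$. Taking imaginary parts, we get
\[
h(y):=\int\frac{y^2\,d\rho(s)}{(s-\lambda)^2+y^2}
=\frac{y(\tau_R+\tau_L)}{|n^R-n^L|^2}.
\]
On the other hand,
\[
\min_{x\in\R}\Bigl(\frac{|n^R-x|^2}{\tau_R}+\frac{|n^L-x|^2}{\tau_L}\Bigr)
=\tau_R+\tau_L+\frac{(\re n^R-\re n^L)^2}{\tau_R+\tau_L}
=\frac{|n^R-n^L|^2}{\tau_R+\tau_L}.
\]
Thus $1/h(y)=\min\{H^R_y(u)+H^L_y(u):\ u_0=1\}$, and Lemma 4.1 yields
\[
c(Y/y)^\delta h(y)\le h(Y)\le C(Y/y)^{2-\delta}h(y),\qquad 0<y\le Y\le1.
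\tag{4.5}
\]
Since $h(Y)\le1\le Ch(1)$, the right inequality also holds for $y\le1<Y$.

Clearly $\rho(B(\lambda,y))\le2h(y)$ for all $y>0$. Conversely, for $y\le1$ and
$M\ge1$,
\begin{align*}
h(y)&\le\rho(B(\lambda,My))+\sum_{j\ge0}(2^jM)^{-2}\rho(B(\lambda,2^{j+1}My))\\
&\le\rho(B(\lambda,My))+CM^{-\delta}h(y).
\end{align*}
Fix $M$ with $CM^{-\delta}\le\frac12$ and replace $y$ by $y/M$. As
$h(y/M)\ge M^{-2}h(y)$, we obtain
\[
\rho(B(\lambda,y))\asymp h(y),\qquad 0<y\le1. \tag{4.6}
\]
Together with $h(2y)\le4h(y)$ and $h(1)\ge c$, this proves B). By (4.5) and
(4.6), there is a small $c_0$ such that
$\rho(B(\lambda,c_0r))<\rho(B(\lambda,r))$ for all $\lambda\in\Sigma$ and
$r\le1$. This proves A). \eop

\subhead{Sturmian matrices}

\medskip

The spectrum of the matrix (0.3) does not depend on $\theta$. Let $q_j$ be the
denominators of the convergents of $\alpha$. We use the following result of
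Damanik, Killip and Lenz [11, Section 4]: {\it there is $\varepsilon>0$,
depending only on $V$, such that for every $\theta$, every $\lambda\in\Sigma$,
every solution of $Ju=\lambda u$ and every $j\ge1$}
\[
w([1,q_{j+8}])\ge(1+\varepsilon)\,w([1,q_j]). \tag{4.7}
\]

\stm{Lemma 4.2.} {\it If $\alpha$ has bounded partial quotients, then the matrix
(0.3) satisfies D) with a constant $K$ independent of $\theta$.}

\pf The ratios $q_{j+1}/q_j$ are bounded. Given $l\ge1$, apply (4.7) with the
least $j\ge1$ such that $q_j\ge l$. We get
$w([1,Ml])\ge(1+\varepsilon)w([1,l])$, with an integer $M$ depending only on
$\alpha$. This inequality involves finitely many $a_k$. A shift of the sequence
$a_k$ only changes $\theta$, and the set of finite words of a Sturmian sequence
is closed under reversal. Consequently,
\[
\varepsilon\,w(\Lambda)\le w(\Lambda^*) \tag{4.8}
\]
whenever $\Lambda^*$ is an interval of length $M|\Lambda|$ adjacent to the
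interval $\Lambda$, on either side.

By the same symmetries it suffices to prove that $w([1,2l])\le Kw([1,l])$. For
$l<M$ this follows from the boundedness of the one-step transfer matrices. For
$l\ge M$ let $l_0$ be the integer part of $l/M$. If $n\ge l$, then (4.8) gives
\[
\varepsilon\,w([n+1,n+l_0])\le w([n-Ml_0+1,n])\le w([1,n]).
\]
So $w([1,n+l_0])\le(1+1/\varepsilon)w([1,n])$. Since $2Ml_0\ge l$, at most $2M$
such steps take us from $n=l$ to some $n\ge2l$. \eop

\head{5. Calculation of the transport exponents}

For the family (0.3) let $\bar\beta^\pm(p)$ be defined by (0.2) with $M_p(t)$
replaced by $\int_0^1M_p(t)\,d\theta$. The density of states is
$\bar\rho=\int_0^1\rho\,d\theta$. The preceding sections combine to give

\stm{Theorem 5 (the main theorem).} {\it Let $J$ be one of the following:

(i) the semi-infinite Jacobi matrix of a doubling probability measure $\rho$
whose support is compact and uniformly perfect;

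(ii) a Sturmian matrix (0.3) whose frequency has bounded partial quotients,
with arbitrary $V>0$ and $\theta$.

Then for every $p>0$
\[
\beta^\pm(p)=\mathop{{\lim}^\pm}_{t\to\infty}\frac1{p\log t}
\log\int\frac{d\rho(\lambda)}{\omega(B(\lambda,1/t))^p}. \tag{5.1}
\]
For the Jacobi matrix of the equilibrium measure of any uniformly perfect
compact subset of $\R$, and in particular for every Julia matrix,
\[
\beta^\pm(p)=D^\pm_{1-p}(\omega). \tag{5.2}
\]
In case (ii), $\omega=\bar\rho$ and
\[
\bar\beta^\pm(p)=D^\pm_{1-p}(\bar\rho). \tag{5.3}
\]
None of these exponents changes if the moments are averaged over the time
interval $[0,t]$.}

\pf Conditions A)--C) hold by Theorem 3 in case (i), and by Lemma 4.2 and
Theorem 4 in case (ii). Since $\eta$ in (3.9) is arbitrary, we get (0.6) and
(5.1).

By Lemma 1.2, the equilibrium measure of a uniformly perfect set falls under
(i). For $\rho=\omega$, formula (5.1) is (5.2). The Julia set of any polynomial
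of degree at least two is uniformly perfect [20].

In case (ii) the Lyapunov exponent vanishes on $\Sigma$ by C). By the Thouless
formula it equals $\int\log|\lambda-s|\,d\bar\rho(s)$. So $\bar\rho$ is a
probability measure on $\Sigma$ whose potential is constant on $\Sigma$, that is,
$\bar\rho=\omega$. The constants in (3.9) do not depend on $\theta$, and neither
does $\ell$. Integrating (3.9) in $\theta$ gives (5.3).

Finally, $S_p$ is nondecreasing, and $S_p(2t)\le CS_p(t)$ because $\omega$ is
doubling. Hence (3.9) persists, with other constants, when $M_p(t)$ is replaced
by its mean over $[0,t]$. \eop

In the basic examples the upper and lower limits coincide and can be expressed
through the topological pressure $\Pr$. We use the multifractal formalism [21],
[22] in the following form. Let $\nu$ be the Gibbs measure of a H\"older
potential $f$, $\Pr(f)=0$, for a mixing $C^{1+\varepsilon}$ expanding Markov map
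$\Phi$ of a Cantor subset of $\R$. Then $D^+_q(\nu)=D^-_q(\nu)=s/(1-q)$, where
$s$ is the root of
\[
\Pr(qf-s\log|\Phi'|)=0. \tag{5.4}
\]
Also, for H\"older $g$ the function $s\mapsto\Pr(sg)$ is real-analytic. It is
strictly convex unless $g$ is cohomologous to a constant.

Put $\phi=(1+\sqrt5)/2$. Consider the trace map $(x,y,z)\mapsto(2xy-z,x,y)$ on
the surface $x^2+y^2+z^2-2xyz=1+V^2/4$. Its nonwandering set is hyperbolic and
has entropy $\log\phi$ (see [14]). Let $g$ be the logarithm of the unstable
derivative on this set, and let $\mathcal P(s)=\Pr(-sg)$.

\stm{Corollary 5.1.} {\it For the Fibonacci Hamiltonian with any $V>0$, the
exponents $\bar\beta^\pm(p)$ have a common value $\bar\beta(p)$. It is determined
by
\[
\mathcal P\bigl(p\,\bar\beta(p)\bigr)=(1-p)\log\phi,\qquad p>0. \tag{5.5}
\]
The function $\bar\beta$ is real-analytic and strictly increasing, and
$\bar\beta(1)=\dim_H\Sigma$.}

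\pf The following facts are established in [14] for every $V>0$. The line
$\lambda\mapsto((\lambda-V)/2,\lambda/2,1)$ meets the stable lamination of the
nonwandering set transversally, exactly at $\lambda\in\Sigma$. The set $\Sigma$
is a dynamically defined Cantor set. The density of states is obtained from the
measure of maximal entropy by projection along the stable manifolds. Finally,
$\dim_H\bar\rho<\dim_H\Sigma$.

Hence (5.4) applies to $\bar\rho$, with $f=-\log\phi$ and with $g$ in the role of
$\log|\Phi'|$. For $q=1-p$ it turns (5.3) into (5.5). For $p=1$, (5.5) is Bowen's
equation for $\dim_H\Sigma$. Analyticity follows from $\mathcal P'<0$.

The inequality between the dimensions shows that $g$ is not cohomologous to a
constant, so $\mathcal P$ is strictly convex. The root $s=p\bar\beta(p)$ of (5.5)
increases with $p$, and
\[
\bar\beta(p)=\frac{s\log\phi}{\mathcal P(0)-\mathcal P(s)}.
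\]
By strict convexity this quotient strictly increases with $s$. \eop

In the same way, for an expanding polynomial $T$ of degree $d$ with real Julia
set, (5.2) and (5.4) give $\beta^+=\beta^-=\beta$ and
$\Pr(-p\beta(p)\log|T'|)=(1-p)\log d$.

Our last statement confirms the effect observed in [5].

\stm{Corollary 5.2.} {\it Let $\rho$ be the standard measure on the middle-thirds
Cantor set, all of whose dimensions equal $\log2/\log3$. For its Jacobi matrix,
$\beta^+(p)=\beta^-(p)$. This function is strictly increasing and exceeds
$\log2/\log3$ for all $p>0$.}

\pf The measure $\rho$ falls under case (i). By the results of Makarov and
Volberg [23], [24], $\omega$ is comparable with the Gibbs measure of a H\"older
potential $f$, $\Pr(f)=0$, for the map $x\mapsto3x\ {\rm mod}\ 1$, and $\omega$ is
singular with respect to $\rho$. In particular, $f$ is not cohomologous to a
constant.

Since $\omega$ is doubling, summation over the intervals $\mathcal I$ of
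generation $n$ gives
\[
S_p(3^n)\asymp2^{-n}\sum_{\mathcal I}\omega(\mathcal I)^{-p}\asymp e^{nF(p)},
\qquad F(p)=\Pr(-pf)-\log2.
\]
By (5.1) and the monotonicity of $S_p$, we have $\beta^\pm(p)=F(p)/(p\log3)$.
The function $F$ is strictly convex, $F(0)=0$ and $F(-1)=-\log2$. So $F(p)/p$ is
strictly increasing and exceeds $\log2$ for $p>0$. \eop

\stm{Remark.} For a fixed phase $\theta$, formula (5.1) involves the spectral
measure of that phase. We do not claim that the individual exponents
$\beta^\pm(p)$ coincide with each other or with $\bar\beta^\pm(p)$.

\newpage

\centerline{\Large REFERENCES}

\bigskip

\begin{enumerate}
\setlength{\itemsep}{0pt}
\item {\it M.~Kudryavtsev,} On an inverse problem for finite-difference
operators of second order. arXiv preprint (2001).
\item {\it I.~Guarneri,} Spectral properties of quantum diffusion on discrete
lattices. Europhys. Lett. (1989), v.~10, p.~95--100.
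\item {\it Y.~Last,} Quantum dynamics and decompositions of singular continuous
spectra. J. Funct. Anal. (1996), v.~142, p.~406--445.
\item {\it J.-M.~Barbaroux, F.~Germinet and S.~Tcheremchantsev,} Fractal
dimensions and the phenomenon of intermittency in quantum dynamics. Duke Math. J.
(2001), v.~110, p.~161--193.
\item {\it I.~Guarneri and G.~Mantica,} Multifractal energy spectra and their
dynamical implications. Phys. Rev. Lett. (1994), v.~73, p.~3379--3382.
\item {\it F.~Pi\'echon,} Anomalous diffusion properties of wave packets on
quasiperiodic chains. Phys. Rev. Lett. (1996), v.~76, p.~4372--4375.
\item {\it G.~Mantica,} Quantum intermittency in almost-periodic lattice systems
derived from their spectral properties. Physica D (1997), v.~103, p.~576--589.
\item {\it I.~Guarneri and H.~Schulz-Baldes,} Upper bounds for quantum dynamics
governed by Jacobi matrices with self-similar spectra. Rev. Math. Phys. (1999),
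v.~11, p.~1249--1268.
\item {\it J.-M.~Barbaroux and H.~Schulz-Baldes,} Anomalous quantum transport in
presence of self-similar spectra. Ann. Inst. H. Poincar\'e Phys. Th\'eor. (1999),
v.~71, p.~539--559.
\item {\it J.~Bellissard, I.~Guarneri and H.~Schulz-Baldes,} Phase-averaged
transport for quasi-periodic Hamiltonians. Comm. Math. Phys. (2002), v.~227,
p.~515--539.
\item {\it D.~Damanik, R.~Killip and D.~Lenz,} Uniform spectral properties of
one-dimensional quasicrystals, III. $\alpha$-continuity. Comm. Math. Phys. (2000),
v.~212, p.~191--204.
\item {\it R.~Killip, A.~Kiselev and Y.~Last,} Dynamical upper bounds on
wavepacket spreading. Amer. J. Math. (2003), v.~125, p.~1165--1198.
\item {\it D.~Damanik and S.~Tcheremchantsev,} Upper bounds in quantum dynamics.
J. Amer. Math. Soc. (2007), v.~20, p.~799--827; Quantum dynamics via complex
analysis methods: general upper bounds without time-averaging and tight lower
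bounds for the strongly coupled Fibonacci Hamiltonian. J. Funct. Anal. (2008),
v.~255, p.~2872--2887.
\item {\it D.~Damanik, A.~Gorodetski and W.~Yessen,} The Fibonacci Hamiltonian.
Invent. Math. (2016), v.~206, p.~629--692.
\item {\it V.~Andrievskii,} On Chebyshev polynomials in the complex plane. Acta
Math. Hungar. (2017), v.~152, p.~505--524.
\item {\it S.~Jitomirskaya and Y.~Last,} Power-law subordinacy and singular
spectra, I. Half-line operators. Acta Math. (1999), v.~183, p.~171--189.
\item {\it T.~Ransford,} Potential theory in the complex plane. Cambridge
University Press (1995).
\item {\it Ch.~Pommerenke,} Uniformly perfect sets and the Poincar\'e metric.
Arch. Math. (1979), v.~32, p.~192--199.
\item {\it E.B.~Davies,} Spectral theory and differential operators. Cambridge
University Press (1995).
\item {\it R.~Ma\~n\'e and L.F.~da Rocha,} Julia sets are uniformly perfect. Proc.
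Amer. Math. Soc. (1992), v.~116, p.~251--257.
\item {\it D.A.~Rand,} The singularity spectrum $f(\alpha)$ for cookie-cutters.
Ergodic Theory Dynam. Systems (1989), v.~9, p.~527--541.
\item {\it Ya.~Pesin and H.~Weiss,} A multifractal analysis of equilibrium
measures for conformal expanding maps and Moran-like geometric constructions.
J. Stat. Phys. (1997), v.~86, p.~233--275.
\item {\it N.~Makarov and A.~Volberg,} On the harmonic measure of discontinuous
fractals. LOMI preprint E-6-86, Leningrad (1986).
\item {\it A.~Volberg,} On the dimension of harmonic measure of Cantor repellers.
Michigan Math. J. (1993), v.~40, p.~239--258.
\end{enumerate}

\end{document}
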